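\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\sse}{\subseteq}
\newcommand{\lr}{\longrightarrow}
\newcommand{\Op}{\mathcal{O}p}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Stein submanifolds and the Legendrian Whitney trick}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth proper embeddings of one Stein domain into another, of complex dimension at least three, become holomorphic after a deformation of the target. In complex codimension at least two the only obstruction is bundle-theoretic. For hypersurfaces there is exactly one more, a Lefschetz condition on the complement. The same conditions produce convex symplectic submanifolds in any given Weinstein domain. The main step is a Legendrian Whitney trick which realizes every homotopy of a Legendrian across a contact submanifold of codimension two.
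\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This article answers, up to deformation of the ambient structure, the question of which smooth submanifolds of a Stein domain are complex submanifolds. The delicate case is that of hypersurfaces, and we treat it with a Whitney trick for Legendrians.

Y.~Eliashberg showed that, in complex dimension at least three, the existence of a Stein structure is a topological matter \cite{El}. Less is known for pairs. Proper holomorphic embeddings can be constructed when the codimension is large: into Euclidean spaces of about three halves the dimension \cite{EG,Sc}, and into more general targets of more than twice the dimension \cite{DF}. The soft Oka principle of F.~Forstneri\v{c} and M.~Slapar \cite{FS}, which deforms the source, has no such restriction, but its maps need not be proper. The same is true of M.~Gromov's symplectic embeddings of open manifolds in real codimension two \cite{EM,Gr}. For curves in the four-dimensional ball the problem is rigid, since their boundaries are exactly the quasipositive links \cite{BO,Ru}.

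A \emph{Stein domain} is a compact complex manifold whose boundary is the regular maximal level of a strictly plurisubharmonic function. A Stein structure $J'$ on $V$ is a \emph{deformation} of a Stein structure $J$ if $h^*J'$ is homotopic to $J$ through Stein structures, for some diffeomorphism $h$ which is the identity outside a collar of $\dd V$. An embedding $f:W\lr V$ is \emph{neat} if it is transverse to $\dd V$ and $f^{-1}(\dd V)=\dd W$. Our main result is the following:

\begin{theorem}\label{thm:main}
Let $(V,J)$ be a connected Stein domain of complex dimension $n\geq3$, $W$ a Stein domain of complex dimension $n-q$, $1\leq q\leq n-1$, and $f:W\lr V$ a neat smooth embedding. Then $f$ is holomorphic for some deformation of $J$ if and only if:
\begin{itemize}
\item[(i)] $df$ is homotopic, through fiberwise injective bundle maps covering $f$, to a complex linear map, and
\item[(ii)] in the case $q=1$, the pair $(V\setminus f(W),\dd V\setminus f(\dd W))$ is $(n-1)$-connected.
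\end{itemize}
\end{theorem}

The complex structure of $W$ is not changed, and the deformation class of $J$ is arbitrary. If $V$ is simply connected, the diffeomorphism $h$ is isotopic to the identity \cite{Ce} and can be ignored. Forgetting the structure of $W$ gives a purely homotopical criterion:

\begin{corollary}\label{cor:top}
Let $(V,J)$ be a connected Stein domain of complex dimension $n\geq4$. A neat submanifold $W\sse V$ of real codimension two is complex for some deformation of $J$ if and only if $TW$ is homotopic in $TV|_W$ to a field of complex hyperplanes, $(W,\dd W)$ is $(n-2)$-connected, and $(V\setminus W,\dd V\setminus\dd W)$ is $(n-1)$-connected.
\end{corollary}

Hence the smooth types of the hypersurfaces that occur in a deformation class depend only on its almost complex structure. They do not detect exact Lagrangians or symplectic cohomology. In the symplectic category the target need not be deformed at all:

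\begin{theorem}\label{thm:symp}
Let $(V,\la)$ and $(W,\la_W)$ be Weinstein domains, with $V$ connected and $\dim V=2n\geq6$. Let $f:W\lr V$ be a neat embedding of codimension $2q$, $1\leq q\leq n-1$, which satisfies (i) and (ii) for compatible almost complex structures. Then there are a diffeomorphism $h$ of $V$, equal to the identity outside a collar of $\dd V$, and a neat embedding $f'$ isotopic to $h\circ f$, such that $f'(W)$ is symplectic and tangent to the Liouville field near $\dd V$, and $f'^*\la$ is Liouville homotopic to $\la_W$.
\end{theorem}

The idea behind these results is the Legendrian Whitney trick of R.~Casals, D.~Pancholi and F.~Presas \cite{CPP}. They disjoin a Legendrian sphere from a smoothly standard contact disk of codimension two in a ball, by sliding it along a Legendrian bridge. We need arbitrary submanifolds, and we need to prescribe the homotopy class in which the Legendrian ends up:

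\begin{theorem}[Whitney trick along a homotopy]\label{thm:whitney}
Let $N\sse(M^{2m+1},\xi)$, $m\geq2$, be a closed contact submanifold of codimension two, and $\iota:\La\lr M$ a Legendrian embedding of a closed manifold. Let $g:\La\lr M$ be homotopic to $\iota$ and transverse to $N$. Then $\iota$ is Legendrian isotopic to an embedding which is homotopic to $g$ through maps transverse to $N$. In particular, if $g$ misses $N$, then this embedding misses $N$ and is homotopic to $g$ in $M\setminus N$.
\end{theorem}

To our knowledge, the characterization in Theorem \ref{thm:main} was not known for any $n\geq3$. The closest results are as follows. Pushing a Weinstein hypersurface of $\dd V$ into the interior gives the boundary-parallel symplectic submanifolds \cite{Av1,El2}, and O.~Lazarev used Weinstein handlebodies to construct contact embeddings in codimension two \cite{La2}. For a flexible target, Theorem \ref{thm:main} follows from Eliashberg's method and the uniqueness theorem of \cite{CE}. The new point is the passage to an arbitrary target, where we combine Theorem \ref{thm:whitney} with Lazarev's decomposition of Weinstein domains \cite{La1}. On the contact side, existence in codimension two is known from \cite{CPP,HH}, and uniqueness fails \cite{Av2,CaE,CF}; see also the survey \cite{Et}.

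The dimension hypothesis is necessary. For $n=2$, a pushed-in Seifert surface of the left-handed trefoil satisfies (i) and (ii), but this knot is not quasipositive. We also stress that Theorem \ref{thm:main} is a statement up to deformation. It says nothing about embeddings into a fixed complex manifold, such as the round ball.

{\bf Organization.} Section \ref{sec:whitney} contains the proof of Theorem \ref{thm:whitney}, and Section \ref{sec:stein} deduces the other results. We write $\Op(K)$ for an unspecified small neighborhood of $K$. All contact structures are cooriented.

\section{Whitney trick along a homotopy}\label{sec:whitney}

A generic homotopy changes the intersection of two submanifolds by a sequence of surgeries. Each surgery is a push across a half-disk with one face on each submanifold, as in the smooth theory \cite{HQ}. The insight of \cite{CPP} is that a Legendrian can be pushed along an isotropic bridge ending on a contact submanifold of codimension two, and that the push can be cut off in the conormal direction without creating intersections. We will build one such bridge for each surgery.

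Isomorphisms of contact distributions are understood to be conformally symplectic, with positive factor. We freely use the neighborhood theorems for isotropic and contact submanifolds \cite[Section 2.5]{Ge}, in relative form and with prescribed derivative on the contact distribution. We also use general position. Compactly supported contact vector fields span every tangent space, so a generic isotropic immersion is an embedding and misses any given isotropic submanifold. The remaining ingredient is a form of Gromov's $h$-principle:

\begin{lemma}\label{lem:extend}
Let $(M_0,\xi_0)$ and $(M',\xi')$ be contact manifolds of equal dimension, $D\sse M_0$ an isotropic disk, and $\Phi:\xi_0|_D\lr\xi'$ a fiberwise isomorphism covering a map $D\lr M'$. Suppose that, near $\dd D$, it is the derivative of a contact embedding $\phi$ of $\Op(\dd D)$. Then $\phi$ extends to a contact immersion of $\Op(D)$ whose derivative on $\xi_0|_D$ is homotopic to $\Phi$ relative to $\Op(\dd D)$.
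\end{lemma}

\begin{proof}
The relative $h$-principle for isotropic immersions \cite[Chapter 7]{CE} deforms $\Phi|_{TD}$, through isotropic monomorphisms, to the derivative of an isotropic immersion. This homotopy lifts to a homotopy of $\Phi$. Now apply the isotropic neighborhood theorem.
\end{proof}

\subsection{Coordinate system}\label{ssec:model}
Fix $0\leq k\leq m-1$. Write $u=(a,b)\in\R^k\times\R^{m-1-k}$ and $P(u)=1-|a|^2+|b|^2$. Consider $M_0=\R^{2m+1}$, with coordinates $(u,t,p,c,z)$, $p\in\R^{m-1}$, and contact structure
$$\xi_0=\ker(dz-p\,du-c\,dt).$$
It contains the submanifolds
$$Y_0=\{p=z=0\},\qquad \La_0=Y_0\cap\{t=0\},\qquad N_0=\{c=0,\ t=P(u)\}.$$
Here $\La_0$ is Legendrian, $N_0$ is contact of codimension two, and both $Y_0$ and $\La_0$ are transverse to $N_0$. Set $Q_0=Y_0\cap N_0$ and $\Sigma_0=\La_0\cap N_0$. The \emph{model bridge} is the isotropic half-disk
$$B=\{b=0,\ c=0,\ 0\leq t\leq1-|a|^2\}\sse Y_0.$$
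Its faces are the $k$-disks $D_0=B\cap\La_0$ and $D_1=B\cap N_0$. For $k=0$ it is an arc.

In the setting of Theorem \ref{thm:whitney}, perturb $\iota$ to be transverse to $N$. Choose a homotopy $H:\La\times[0,T]\lr M$ from $\iota$ to $g$ which is transverse to $N$, and such that the coordinate $t\in[0,T]$ restricts to a Morse function on $Q=H^{-1}(N)$, with distinct critical values. We argue by induction on the number of critical points. If there are none, every $H_t$ is transverse to $N$ and we are done.

Otherwise, let the lowest critical point have index $k$ and value $t_0$. Take Morse coordinates $u$ on $Q$, so that $t-t_0=-|a|^2+|b|^2$ on $Q$, and extend them to $\La\times[0,T]$. The function $t-t_0+|a|^2-|b|^2$ vanishes on $Q$ and has non-zero differential. Complete it by a function $c$ to a pair of equations for $Q$. Then $(u,c,t)$ are local coordinates. The pair $(\La\times[0,T],Q)$ is a product below the level $t_0$, so we may stretch this chart down to $t=0$ and rescale. We may thus assume that $t_0=1$ and that
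\begin{quote}
a neighborhood of $B$ in $Y_0\cap\{t\geq0\}$ is identified with an open subset of $\La\times[0,T]$, preserving $t$ and $\dd_t$, in such a way that $Q=Q_0$.
\end{quote}
These reparametrizations change $H_0$ and $H_T$ only by diffeomorphisms of $\La$ isotopic to the identity, which is harmless.

Let $\nu_0\sse\xi_0$ and $\nu\sse\xi$ be the symplectic normal bundles of $N_0$ and $N$. Along $Q_0$, the derivative of $H$ induces an isomorphism
$$\psi:\nu_0\cong TY_0/TQ_0\lr TM/TN\cong\nu.$$
Replacing $c$ by $-c$ in the chart if necessary, we assume that $\psi$ preserves orientations.

\subsection{Construction of the bridge}
Call a deformation of $H$ \emph{admissible} if $H_T$ is fixed, $H_0$ remains a Legendrian embedding, and $H$ remains transverse to $N$ with $H^{-1}(N)=Q$.

\begin{proposition}\label{prop:bridge}
After an admissible deformation of $H$, there is a contact embedding $\phi$ of $\Op(B)\sse M_0$ into $M$ such that
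$$\phi=H\ \text{ on }\ Y_0\cap\{t\geq0\},\qquad \phi^{-1}(N)=N_0,\qquad \phi^{-1}(H_0(\La))=\La_0.$$
\end{proposition}

Admissible deformations can be produced locally. Consider a homotopy of the germ of $H$ along a compact set, fixed on $\La\times\{0\}$, through maps transverse to $N$ with preimage $Q$. Cutting off the homotopy parameter gives an admissible deformation, because along $Q$ the additional term in the derivative is tangent to $N$. Likewise, a Legendrian isotopy of $H_0$ which stays transverse to $N$, with constant preimage $\Sigma=H_0^{-1}(N)$, can be inserted in a collar where $Q$ is a product.

\begin{proof}[Proof of Proposition \ref{prop:bridge}]
We construct $\phi$ successively near $D_0$, $D_1$ and $B$. We identify $\Sigma$ with its image, an isotropic submanifold of $N$ of dimension $m-2$, and write $\xi_N=\xi\cap TN$.

\emph{Step 1: The face $D_0$.} Near $\dd D_0$, choose a complement $\ell$ of $T\Sigma$ in $T\La|_\Sigma\sse\xi_N\oplus\nu$. By transversality, $\ell$ projects isomorphically onto $\nu$. Since $\ell$ is isotropic, its projection to $\xi_N$ is a symplectic plane carrying the opposite area form. This plane is symplectically orthogonal to $T\Sigma$, and $T\Sigma$ is Lagrangian in its orthogonal complement in $\xi_N$. Hence
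$$\xi|_\Sigma\cong(T\Sigma\oplus T^*\Sigma)\oplus\overline{\nu}\oplus\nu,$$
where $\xi_N$ consists of all summands but the last, and $T\La$ is the sum of $T\Sigma$ and the diagonal of $\overline\nu\oplus\nu$. The same description holds in the model, and $\psi$ preserves orientations. Therefore $dH_0$ extends, along $\Sigma_0$ near $\dd D_0$, to an isomorphism $\xi_0\lr\xi$ which takes $\xi_{N_0}$ to $\xi_N$.

The neighborhood theorems for $\Sigma\sse N$ and $N\sse M$ realize this isomorphism by a contact embedding $\phi$ of $\Op(\dd D_0)$ with $\phi^{-1}(N)=N_0$. The Legendrian embeddings $H_0$ and $\phi|_{\La_0}$ agree to first order along $\Sigma_0$. Up to a reparametrization which is the identity to first order along $\Sigma_0$, the second is thus the $1$-jet, over the first, of a function vanishing to third order along $\Sigma_0$. Cut off this function and this reparametrization very close to $\dd D_0$. We obtain a $C^1$-small Legendrian isotopy, fixed to first order along $\Sigma$, after which $H_0=\phi|_{\La_0}$ near $\dd D_0$.

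The Legendrian neighborhood theorem now extends $\phi$ to $\Op(D_0)$, with $\phi=H_0$ on $\La_0$. We still have $\phi^{-1}(N)=N_0$, since $D_0\setminus\dd D_0$ misses $Q$. Interpolate between $H$ and $\phi|_{Y_0}$ along the geodesics of a metric for which $N$ is totally geodesic. This sends $Q$ into $N$, and it keeps the normal derivative along $\dd D_0$, which is determined by $H_0$. So after an admissible deformation we have $H=\phi$ near $D_0$.

\emph{Step 2: The face $D_1$.} Since $B$ deformation retracts onto $D_0$, the derivative of $\phi$ extends to a fiberwise isomorphism $\Phi:\xi_0|_B\lr\xi$ covering $H|_B$. Along $D_1$ we have two conformally symplectic monomorphisms $\nu_0\lr\xi$, namely $\Phi|_{\nu_0}$ and $\psi$, and they agree near $\dd D_1$. At a point, the space of such monomorphisms has the homotopy type of $S^{2m-1}$, and $k<2m-1$. After a homotopy of $\Phi$ relative to $\Op(D_0)$, we may therefore assume that $\Phi=\psi$ on $\nu_0|_{D_1}$. Then $\Phi$ takes $\xi_{N_0}$ to $\xi_N$ along $D_1$.

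Apply Lemma \ref{lem:extend} to $D_1\sse N_0$, with target $N$. It extends $\phi|_{N_0}$ to a neighborhood of $D_1$ in $N_0$. By general position in $N$, the disk $\phi(D_1)$ is embedded and meets $\Sigma$ only along its boundary. Transport $\psi$ along the homotopy given by the lemma. The neighborhood theorem for $N$ extends $\phi$ to $\Op(D_1)\sse M_0$, with this normal derivative.

By construction, $H|_{D_1}$ and $\phi|_{D_1}$ are homotopic in $N$ relative to $\Op(\dd D_1)$, together with their normal derivatives. Using tubular neighborhoods of $Q$ and $N$, this gives an admissible deformation after which $H=\phi$ near $\dd B=D_0\cup D_1$. The homotopy of the lemma also deforms $\Phi$ to an isomorphism which covers the new $H|_B$ and equals $d\phi$ near $\dd B$.

\emph{Step 3: The interior.} Choose a smooth disk $B'$ in the interior of $B$, so large that $\phi$ is defined near the closure of $B\setminus B'$. We have $H(B')\sse M\setminus N$. Apply Lemma \ref{lem:extend} to $B'$, with target $M\setminus N$. By general position, $\phi|_B$ is an embedding which meets $H_0(\La)$ only along $D_0$. It meets $N$ only along $D_1$. Thus $\phi$ is an embedding near $B$, with the required preimages. Finally, $H|_{B'}$ and $\phi|_{B'}$ are homotopic in $M\setminus N$ relative to $\Op(\dd B')$, so a last admissible deformation gives $H=\phi$ near $B$.
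\end{proof}

\subsection{The slide}
We now complete the proof of Theorem \ref{thm:whitney}. The cut-off below is the one of \cite[Section 2]{CPP}, written with a generating function.

Fix $\e>0$ small, so that $1$ is the only critical value of $t|_Q$ in $[0,1+\e]$. Choose functions $\mu,\beta:[0,\infty)\lr[0,\infty)$ such that
$$\mu(0)=1+\e,\quad -1<\mu'\leq0,\quad \mu|_{[1+2\e,\infty)}=0,\qquad \beta(0)=1,\quad\beta'\leq0,\quad\beta|_{[\e,\infty)}=0,$$
and set $\rho(u)=\mu(|a|^2)\beta(|b|^2)$. Next take $\delta>0$ and a function $\kappa(c)$ supported in $[-\delta,\delta]$, with $\kappa(c)=c$ near $0$ and $-\e\leq\kappa'\leq1$. For $s\in[0,1]$, define $\La_0^s$ as the following graph over the coordinates $(u,c)$:
$$t=s\rho(u)\kappa'(c),\qquad p=-s\kappa(c)\nabla\rho(u),\qquad z=s\rho(u)\big(c\kappa'(c)-\kappa(c)\big).$$
Substitution shows that $dz-p\,du-c\,dt$ vanishes on $\La_0^s$. If $\e$, and then $\delta$, are small enough, $\La_0^s$ differs from $\La_0$ only in a compact subset of the domain of $\phi$. Since $\phi^{-1}(H_0(\La))=\La_0$, we obtain a Legendrian isotopy from $H_0$ to an embedding $\iota'$.

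The intersection with $N_0$ takes place in $\{c=0\}$. There $p=z=0$ and $\kappa'=1$. So we may contract $p$ and $z$ to zero, and deform $\kappa'$ away from $c=0$ to a bump function $0\leq\kappa_+\leq1$, without changing the intersection with $N_0$ or its transversality. This joins $\iota'$ to the restriction of $H$ to the graph of
$$\theta:\La\lr[0,1+\e],\qquad\theta=\rho(u)\kappa_+(c),$$
where $\theta$ is extended by zero outside the chart.

We claim that the graphs of $\theta_s=(1-s)\theta+s(1+\e)$, $s\in[0,1]$, are all transverse to $Q$. Let $X$ be a gradient-like vector field for $t|_Q$ which equals $-a\,\dd_a+b\,\dd_b$ in the chart. On $Q$ we have $\theta=\rho$ and $t=P(u)$, so in the chart
$$X(t-\theta_s)\ \geq\ 2|a|^2\big(1-|\mu'|\big)+2|b|^2.$$
Hence $X(t-\theta_s)>0$ on $Q\cap\{t\leq1+\e\}$, except at the critical point. At that point $t=1$ and $\theta_s=1+\e$, so it lies on none of the graphs. This proves the claim.

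Consequently $\iota'$ is homotopic to $H_{1+\e}$ through maps transverse to $N$. Concatenating with $H|_{\La\times[1+\e,T]}$ gives a homotopy from $\iota'$ to $g$ with one critical point fewer. This finishes the induction. For the last assertion of the theorem, note that the diffeomorphism type of the preimage of $N$ is constant in a family of maps transverse to $N$.\hfill$\Box$

\subsection{Higher codimension}
In codimension at least four no bridge is needed.

\begin{lemma}\label{lem:high}
Let $N\sse(M^{2m+1},\xi)$, $m\geq2$, be a closed contact submanifold of codimension at least four. If a Legendrian embedding $\iota$ of a closed manifold is homotopic to a map $g$ into $M\setminus N$, then it is Legendrian isotopic to an embedding which is homotopic to $g$ in $M\setminus N$.
\end{lemma}

\begin{proof}
A generic homotopy from $\iota$ to $g$ is an isotopy except for finitely many self-crossings. Push each crossing off the end of the homotopy. This changes $g$ by finger moves along arcs, which we choose disjoint from $N$. So we may assume that $g=\Psi_1\circ\iota$ for a smooth isotopy $\Psi_t$ of $M$.

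The embeddings $j_t=\Psi_t^{-1}|_N$ start at a contact embedding, so they form a path of formal contact embeddings, and $j_1(N)$ misses $\iota(\La)$. Gromov's $h$-principle for contact embeddings in codimension at least four is parametric, relative and $C^0$-dense \cite[Section 12.3]{EM}. It deforms $j_t$, relative to $t=0$ and by $C^0$-small isotopies, to a path of contact embeddings. Extend this path to a contact isotopy $\Theta_t$. During the deformation $j_1(N)$ stays disjoint from $\iota(\La)$. By isotopy extension, $\Theta_1^{-1}\circ\iota$ is therefore isotopic to $g$ in $M\setminus N$.
\end{proof}

\section{Application to Stein submanifolds}\label{sec:stein}

Theorem \ref{thm:main} will be reduced to the following statement about trivial cobordisms. When all handles of a cobordism on $M$ are attached away from $N\sse M$, we write $N\times I$ for the cylinder over $N$ inside it.

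\begin{theorem}\label{thm:cobordism}
Let $C$ be a Weinstein cobordism of dimension $2n\geq6$, diffeomorphic to $M\times I$, with connected negative end $M$ and with handles of index $n-1$ and $n$ only. Let $N\sse M$ be a closed contact submanifold of positive codimension. After creating canceling pairs of handles and moving the attaching spheres by isotropic isotopies, all handles are attached away from $N$, and $(C,N\times I)$ is diffeomorphic to $(M,N)\times I$ relative to $M$.
\end{theorem}

Besides Section \ref{sec:whitney}, we use the following known results, all for $n\geq3$.

\begin{itemize}
\item[(A)] \cite{El}, \cite[Chapter 8]{CE}, \cite{FK}. Let $U$ be a Stein domain and $S\sse\dd U$ a framed isotropic sphere. The complex structure of $U$ extends over a handle attached along $S$, in such a way that the result is a Stein domain whose boundary agrees with $\dd U$ outside a given neighborhood of $S$. Its Weinstein structure is homotopic to the one given by Weinstein handle attachment.

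\item[(B)] \cite{El}, \cite[Chapter 13]{CE}. Suppose that a smooth handle of index at most $n$ is attached to a Stein or Weinstein domain $U^{2n}$, and that the almost complex structure is extended over it. After an isotopy of the attaching map within a given neighborhood of its image, and a homotopy of the extension, the handle is a Weinstein handle. If its index is $n$, the attaching sphere can be taken to be loose \cite{Mu}.

\item[(C)] \cite[Chapters 13--15]{CE}. Every Weinstein structure is homotopic to one induced by a Stein structure. Stein structures whose Weinstein structures are homotopic are Stein homotopic. Flexible Weinstein structures whose almost complex structures are homotopic are Weinstein homotopic.

\item[(D)] \cite{La1}. Every Weinstein domain $V^{2n}$ is Weinstein homotopic to a union $V_0\cup C$, where $V_0$ is flexible and $C$ is a smoothly trivial Weinstein cobordism with two handles, of index $n-1$ and $n$.

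\item[(E)] \cite{Wa}. Let $E$ be a compact cobordism of dimension $d$, possibly with a trivial vertical boundary, and $\dd_+E$ one of its ends. If $(E,\dd_+E)$ is $r$-connected and $r\leq d-4$, then $E$ has a handle decomposition on $\dd_+E$ with no handles of index at most $r$.
\end{itemize}

\subsection{Intuition for Theorem \ref{thm:main}}
A neighborhood of $W$ in its normal bundle is a Stein domain which contains $W$ as a complex submanifold. Condition (ii) says that $V$ is obtained from it by attaching handles which avoid $\dd W$ and have admissible indices. This makes $f$ holomorphic, but for a flexible Stein structure, which is in general the wrong one.

By (D), the right structure differs from the flexible one by a smoothly trivial cobordism. All of its symplectic content lies in one Legendrian sphere, which need not be loose and may have to be moved across $\dd W$. This parallels \cite{CPP}, where a contact embedding is first built in an overtwisted manifold and a single Legendrian stands between it and the original manifold. Here disjointness is not enough, because an arbitrary disjoining isotopy would change the knot type of $W$. We therefore choose the homotopy class of the Legendrian in the complement of $\dd W$ so that the $s$-cobordism theorem applies to the exterior.

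\subsection{Proof of Theorem \ref{thm:cobordism}}
Set $m=n-1\geq2$, $\pi=\pi_1(M)$ and $\pi'=\pi_1(M\setminus N)$. The map $\pi'\lr\pi$ is onto. By general position, $C$ is obtained by attaching $r$ handles of index $m$ along subcritical spheres $S_i\sse M$, and then $r$ handles of index $m+1$ along a Legendrian link $\La=\bigsqcup\La_j$ in the resulting boundary $M_1$.

The incidence matrix $A\in GL_r(\Z[\pi])$ has trivial Whitehead torsion. After creating canceling pairs, it is a product of elementary matrices and of diagonal matrices with entries in $\pm\pi$. Lifting each factor, we obtain a lift $A'\in GL_r(\Z[\pi'])$ of $A$ with trivial torsion.

\emph{The subcritical handles.} Since $M\lr C$ is a homotopy equivalence, the core of the $i$-th handle of index $m$ is homotopic in $C$, relative to $S_i$, to a disk $\Delta_i\sse M$. As $\dim M=2m+1$, we can take these disks embedded and disjoint. Shrinking them gives a smooth isotopy which moves the $S_i$ into disjoint small balls in $M\setminus N$. By the $C^0$-dense parametric $h$-principle for subcritical isotropic embeddings \cite[Chapter 7]{CE}, it can be approximated by an isotropic isotopy, which we extend to a contact isotopy. After this, each $S_i$ lies in its ball, and $\Delta_i$ is homotopic relative to $S_i$ to a disk in that ball.

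Now $N\sse M_1$ and $\pi_1(M_1\setminus N)=\pi'$. Let $C_1$ be the part of $C$ between $M$ and $M_1$. It is homotopy equivalent to the wedge of $M$ and $r$ spheres $e_i$, each the union of a core and $\Delta_i$. It is obtained from $M_1$ by attaching handles of index $m+2$, so
$$\pi_m(M_1)\cong\pi_m(C_1)\cong\pi_m(M)\oplus\bigoplus_{i=1}^r\Z[\pi]\,e_i.$$
By our choices, the classes $e_i$ are represented in $M_1\setminus N$ and are null-homotopic in $C$.

\emph{The critical handles.} Write $[\La_j]=x_j+\sum_iA_{ji}e_i$, with $x_j\in\pi_m(M)$. Both $\La_j$ and the $e_i$ are null-homotopic in $C$, and $\pi_m(M)\lr\pi_m(C)$ is injective. Hence $x_j=0$. It follows that $\La$ is homotopic to a map into $M_1\setminus N$ whose $j$-th component represents
$$\sum_iA'_{ji}\,e_i\in\pi_m(M_1\setminus N).$$
Apply Theorem \ref{thm:whitney} if $N$ has codimension two, and Lemma \ref{lem:high} otherwise. After a Legendrian isotopy, $\La$ lies in $M_1\setminus N$ and its components represent these classes.

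\emph{The exterior.} Let $M^\circ$ be the complement in $M$ of a thin open tubular neighborhood of $N$. The exterior $C^\circ$ of $N\times I$ is obtained from $M^\circ\times I$ by attaching all the handles, and its vertical boundary is a product. The handles of index $m$ are attached along spheres which are null-homotopic in $M^\circ$. The remaining handles, and all the dual handles, have index at least three. So both ends of $C^\circ$ include isomorphically on fundamental groups.

The chain complex of $(C^\circ,M^\circ)$ over $\Z[\pi']$ has a single non-zero differential. It is given by $A'$, up to multiplying rows by elements of $\pm\pi'$. Thus $C^\circ$ is an $h$-cobordism with trivial torsion, of dimension $2n\geq6$. By the $s$-cobordism theorem \cite{Ke}, the product structure on its vertical boundary extends over $C^\circ$. Gluing back the tubular neighborhood of $N\times I$ proves the theorem.\hfill$\Box$

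\subsection{Proof of Theorem \ref{thm:main}}
We identify $W$ with $f(W)$.

\emph{The conditions are necessary.} A deformation of $J$ is homotopic to $J$ as an almost complex structure, which gives (i). For (ii) we use the Andreotti--Frankel argument. Suppose that $W$ is a complex hypersurface, cut out by a holomorphic section $\sigma$ of a Hermitian line bundle. Let $\varphi$ be strictly plurisubharmonic, with $\dd V$ as its regular maximal level. Near $\dd V$, choose a vector field $X$ tangent to $W$ with $X\varphi=1$. Then $X\log|\sigma|^2$ is bounded.

For large $K$, the function $K\varphi+\log|\sigma|^2$ is therefore strictly plurisubharmonic on $V\setminus W$ and increases along $X$. It tends to $-\infty$ at $W$ and has no critical points near $W$. Perturb it to a Morse function, and extend $X$ to a gradient-like vector field. The stable manifolds have dimension at most $n$ and miss $\dd V$. A generic disk of dimension at most $n-1$ with boundary on $\dd V\setminus\dd W$ avoids them, and the flow pushes it into $\dd V\setminus\dd W$. This is (ii).

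We now assume (i) and (ii), and construct the deformation in four steps.

\emph{Step 1: The exterior of $W$.} Let $E$ be the complement of an open tubular neighborhood of $W$, and $\dd_+E=E\cap\dd V$. We claim that $(E,\dd_+E)$ is $(n-1)$-connected. For $q=1$ this is (ii). For $q\geq2$, the spaces $\dd_+E$, $E$, $\dd V$ and $V$ have the same fundamental group. With coefficients in its group ring, the Thom isomorphism gives an exact sequence
$$H_{j+1-2q}(W,\dd W)\lr H_j(E,\dd_+E)\lr H_j(V,\dd V).$$
A Stein domain of complex dimension $d$ is built on its boundary with cells of dimension at least $d$. So both outer groups vanish for $j<n$, and the claim follows from the Hurewicz theorem.

Apply (E), noting that $n-1\leq2n-4$, and turn the handle decomposition upside down. We conclude that $V$ is obtained from a tubular neighborhood of $W$ by attaching handles of index at most $n$ away from $\dd W$.

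\emph{Step 2: A Stein tubular neighborhood.} The homotopy in (i) extends to a homotopy of automorphisms of $TV|_W$. Hence $J$ is homotopic to an almost complex structure for which $TV|_W=TW\oplus L$ as complex bundles. Give $L$ a holomorphic structure, by Grauert's Oka principle. Embed it holomorphically in a trivial bundle, and let $|v|$ be the induced norm.

Let $\varphi_W\leq0$ be a strictly plurisubharmonic Morse function on $W$ with regular zero level $\dd W$. Then $\varphi_W+|v|^2$ is strictly plurisubharmonic on $L$, and its critical points are those of $\varphi_W$, with the same indices. Thus
$$U=\{\varphi_W+|v|^2\leq0\}\sse L$$
is a subcritical Stein domain, containing $W$ as a neat complex submanifold. We identify $U$ with the tubular neighborhood of Step 1, with its corners rounded. Then $J$ is homotopic to an almost complex structure which agrees with that of $U$.

\emph{Step 3: A flexible structure.} Attach the handles of Step 1 one at a time, using (A) and (B), with loose attaching spheres in index $n$. The neighborhoods in (A) and (B) can be chosen disjoint from $\dd W$. We obtain a flexible Stein structure $J_0$ on $V$ for which $f$ is holomorphic, and which is homotopic to $J$ as an almost complex structure.

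\emph{Step 4: The given deformation class.} By (D), the Weinstein structure of $(V,J)$ is homotopic to $V_0\cup C$. The cobordism $C$ is a collar of $\dd V$. Shrinking $V$ onto $V_0$ along this collar, we regard $V_0$ as a flexible structure on $V$ in the almost complex class of $J$. By (C), it is Weinstein homotopic to the structure of $(V,J_0)$. By Gray's theorem, we can therefore attach $C$ to the boundary $M$ of $(V,J_0)$. Under any identification of $C$ with a collar, the result is homotopic to the Weinstein structure of $(V,J)$, up to a diffeomorphism which is the identity outside a collar.

The boundary $N=\dd W$ is a contact submanifold of $M$. Apply Theorem \ref{thm:cobordism} to $C$ and $N$, which does not change the Weinstein homotopy class. Attach the resulting handles to $(V,J_0)$ as Stein handles, using (A), away from $N$. This is done in two rounds. After the first round, Gray's theorem identifies the Stein boundary with $M_1$. It takes $\dd W$ to a contact submanifold smoothly isotopic to $N$, which is all that the second half of the proof of Theorem \ref{thm:cobordism} uses.

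We obtain a Stein domain $V'$ in which $W$, with its original complex structure, is a neat complex submanifold. Since $(C,N\times I)$ is a product, there is a diffeomorphism $V'\lr V$ which is the identity outside a collar and restricts to $f$ on $W$. It carries the complex structure of $V'$ to a Stein structure $J'$ on $V$ for which $f$ is holomorphic. By (C), $J'$ is a deformation of $J$.\hfill$\Box$

\subsection{Proofs of Corollary \ref{cor:top} and Theorem \ref{thm:symp}}
A neat complex hypersurface in a Stein domain is itself a Stein domain, so the conditions in Corollary \ref{cor:top} are necessary. Conversely, the first condition gives $W$ an almost complex structure. Since $n-2\leq\dim W-4$, the second condition and (E) give it a handle decomposition with indices at most $n-1$. By Eliashberg's theorem \cite{El}, the almost complex structure is homotopic to a Stein structure. The inclusion of $W$ then satisfies (i) and (ii), and Theorem \ref{thm:main} applies.

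For Theorem \ref{thm:symp}, replace both Weinstein structures by homotopic ones which come from Stein structures. For $W$ this is possible in every dimension \cite[Chapter 13]{CE}. The Liouville form of the domain $U$ in Step 2 is invariant under the circle action on $L$, so its Liouville field is tangent to the fixed set $W$. Carry out Steps 3 and 4 with Weinstein handles. This gives a Weinstein domain $(V',\la')$ whose Liouville field is tangent to $W$. Moreover, $(V',\la')$ is Weinstein homotopic to $(V,\la)$ under a diffeomorphism which takes the inclusion of $W$ to $h\circ f$, for some $h$ as in the statement.

By Moser's argument, the homotopy gives a diffeomorphism of the completions $\widehat V'\lr\widehat V$ which pulls back $\la$ to $\la'+dG$, with $G$ compactly supported \cite[Chapter 11]{CE}. The image of the completion $\widehat W$ is thus symplectic, and it is tangent to the Liouville field outside a compact set. Use the negative Liouville flow to move this compact set into the interior of $V$, and intersect with $V$. The result is a neat symplectic submanifold in the isotopy class of $h\circ f$. Its Liouville form differs from $\la_W$ by a constant factor, an exact form supported in the interior, and a displacement of the boundary along the Liouville flow. It is therefore Liouville homotopic to $\la_W$.\hfill$\Box$

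\end{document}
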